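# Deterministic Online Edge Coloring of Multigraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study online edge coloring of multigraphs whose edges arrive one by one, in adversarial order. The greedy algorithm uses $2\Delta-1$ colors. For simple graphs of large maximum degree $\Delta$, it is now known that $(1+o(1))\Delta$ colors suffice [BSVW STOC'24, FOCS'25]. For multigraphs, the published improvements on greedy are randomized. They also require random arrival order [AMSZ FOCS'03], vertex arrivals [NSW SODA'25], or edge multiplicities $o(\Delta)$.

We remove all of these restrictions. We give a *deterministic* polynomial-time algorithm that colors every $n$-vertex multigraph with $1.93\Delta$ colors, and every bipartite multigraph with $1.86\Delta$ colors, for all sufficiently large $\Delta=\Omega(\log n)$. We also show that for $\Delta=o(\log n)$, even randomized algorithms facing an oblivious adversary cannot improve on greedy by a constant factor. Thus the degree threshold for beating greedy on multigraphs is $\Theta(\log n)$, with or without randomness. On simple graphs, by contrast, randomness lowers it to $\Theta(\sqrt{\log n})$.

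## 1 Introduction

Suppose that the edges of a multigraph of maximum degree $\Delta$ are presented one at a time. Each edge must receive its final color before the next is shown, and edges that meet must receive different colors. Offline, $\Delta$ colors suffice for bipartite multigraphs and $\lfloor 3\Delta/2\rfloor$ suffice in general [Sha49]. Online, taking the first available color uses up to $2\Delta-1$.

Bar-Noy, Motwani and Naor [BMN92] proved that this greedy algorithm is optimal when $\Delta$ is small, and conjectured that it can be beaten when $\Delta$ is large. For *simple* graphs the picture is now complete up to lower-order terms. One can achieve $(1+o(1))\Delta$ colors deterministically for $\Delta=\omega(\log n)$, and with randomness for $\Delta=\omega(\sqrt{\log n})$. Both thresholds are tight [BSVW24, BSVW25b].

Much less is known once parallel edges are allowed, although they are the norm in applications such as switch scheduling [AMSZ03]. The first results for multigraphs under adversarial arrivals were stated by Naor, Srinivasan and Wajc [NSW25], for bipartite multigraphs whose vertices arrive on one side. Under edge arrivals with unrestricted multiplicities, we know of no published algorithm, even a randomized one, that uses $(2-\Omega(1))\Delta$ colors.

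We show that greedy can be beaten in this setting, and that no randomness is needed.

**Theorem 1.1.** *There are a constant $C$ and a deterministic polynomial-time online algorithm that edge-colors every $n$-vertex multigraph of known maximum degree $\Delta\ge C\ln n$, under edge arrivals, with at most $1.93\Delta$ colors. For multigraphs known to be triangle-free, and in particular bipartite, $1.86\Delta$ colors suffice.*

The algorithm needs only an upper bound on the degree, so it uses $1.93\Delta+O(\log n)$ colors for every $\Delta$. The logarithmic degree requirement cannot be avoided, even with randomness.

**Theorem 1.2.** *Let $r\ge2$ and $1\le\Delta\le(\log_2 n)/(9r)$ be integers. For every randomized online algorithm there is a fixed $n$-vertex bipartite multigraph of maximum degree $\Delta$, with a fixed edge order, on which the algorithm uses at least $2\Delta-\lceil\Delta/r\rceil$ colors with probability $1-o(1)$.*

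We do not determine the best constant for large $\Delta$. For general multigraphs it lies between $3/2$ and $1.93$.

### 1.1 Overview of our approach

Greedy needs almost $2\Delta$ colors for an edge $uv$ only if $u$ and $v$ have used almost disjoint sets of almost $\Delta$ colors each. We therefore aim to make these sets overlap in $\Omega(\Delta)$ colors, without knowing which pairs will later become adjacent.

**The trouble with parallel edges.** The analyses for simple graphs use the fact that a single neighbor has little influence on a vertex. In a multigraph, one neighbor may account for half of a vertex's edges, so the influence of individual neighbors does not average out. We give up on controlling most of the coloring. We control only a part of each vertex's color set, and make no assumption about where the rest lies.

**Reserves.** Each vertex starts with a private random *reserve* of about $\Delta$ colors, taken from a shared set of $3\Delta/2$ colors. It releases about one reserved color per incident edge, whatever happens to that edge. The reserves of different vertices therefore evolve essentially independently. Moreover, the colors used or reserved at a vertex always number about $\Delta$. Keeping the reserves out of circulation thus costs nothing compared to greedy's worst case.

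**Offers.** When an edge arrives, one endpoint may *offer* a released color to the other. The offered color is unused at the offering endpoint. So either the edge can take it, or the receiving endpoint has already used it. In both cases the receiver holds the color from then on, regardless of how the other edges were colored. A vertex of full degree collects about $0.46\Delta$ colors in this way. Offers from different neighbors are independent, and this forces any two vertices to collect many common colors.

**Handling adaptive inputs.** The argument above concerns one color and a fixed input. An adversary that sees our choices may select neighbors whose reserves are atypical. To limit this, we track polynomially many counters, each involving a constant number of vertices. Each counter accumulates little noise, except with probability $e^{-\Omega(\Delta)}$. The adversary can move errors from counters on larger sets to counters on smaller sets, but we show that errors travelling through $k$ levels are damped by a factor of $k!$. A constant number of levels therefore suffices, and a potential function over the counters derandomizes the algorithm.

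Section 3 contains the algorithm and its analysis. Section 4 proves the lower bound.

### 1.2 Related work

For simple graphs under adversarial arrivals, greedy was first beaten for one-sided vertex arrivals [CPW19], then for general vertex arrivals [SW21], and then for edge arrivals [KLS+22, BSVW24]. Deterministic algorithms were obtained in [DGS25, BSVW25a, BSVW25b]. Each of these designs a randomized algorithm for an adaptive adversary and applies the reduction of [BBK+94]. We also start from such an algorithm, but derandomize it with pessimistic estimators [Rag88].

For multigraphs, [AMSZ03] achieve $(1+o(1))\Delta$ colors in the bipartite case, under random-order arrivals with $\Delta=\omega(n^2)$. The work [NSW25] reduces randomized multigraph edge coloring to rounding fractional matchings online. It obtains $1.533\Delta$ colors for bipartite multigraphs under one-sided vertex arrivals with $\Delta=\omega(\log n)$, and its rounding ratio was later improved in [HLRV26]. Under edge arrivals, the rounding theorem of [BSVW24] requires all fractions to be $o(1)$, which corresponds to multiplicities $o(\Delta)$.

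Several ingredients of our proof come from earlier work.

- Private palettes that lose a color at every edge, whether or not the color is assigned, are used for the offline nodes in [BSVW25a]. That paper also defeats an adaptive adversary by applying martingale bounds to sums over many colors.
- Letting vertices bid independently of whether their bids succeed appears in [NSW25].
- Saving colors through repetitions in a neighborhood is a classical offline technique [MR97].
- Our comparison of counters with a deterministic trajectory is in the spirit of the differential equation method [Wor95].
- Our lower bound adapts the construction of [BMN92], with bundles of parallel edges in place of stars.

## 2 Preliminaries

**Problem definition and notation.** The input is a loopless multigraph on a known vertex set $V$ of size $n\ge2$, with a known upper bound $\Delta$ on its degrees. We write $d_v$ for the current degree of $v$. When we process an edge, all quantities refer to the moment just before its arrival, unless stated otherwise.

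**Adversaries.** An *oblivious* adversary fixes the input in advance. An *adaptive* adversary chooses each edge after seeing all of the algorithm's previous random choices.

**Martingales.** We use Ville's inequality: a nonnegative supermartingale with initial value $\Phi_0$ ever exceeds $t\Phi_0$ with probability at most $1/t$. We also need the following bound.

**Fact 2.1.** *If $\mathbb E\xi=0$ and $\mathbb E e^{|\xi|}\le\Gamma$, then $\mathbb E e^{\lambda\xi}\le e^{\lambda^2\Gamma}$ for all $|\lambda|\le1$.*

*Proof.* By the Taylor expansion, $e^{\lambda\xi}\le1+\lambda\xi+\lambda^2e^{|\xi|}$. Take expectations. ∎

**Two elementary inequalities.** The first follows by telescoping.

**Fact 2.2.** *If $0\le b_i\le a_i$ for all $i$, then $\prod_i(a_i-b_i)\ge\prod_i a_i-\sum_i b_i\prod_{j\ne i}a_j$.*

The second concerns the rate at which vertices will receive offers. For $s\in[0,1]$, define
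$$p(s):=\min\Big\{\frac12,\ \frac13+\frac{3s}{8}\Big\},\qquad H(s):=\int_0^s p(t)\,dt,\qquad H_1:=H(1)=\frac{25}{54}.$$

**Fact 2.3.** *For all $s\in[0,1]$, we have $p(s)\le\frac13+\frac23(s-H(s))$ and $H(s)\ge H_1-\frac{1-s}{2}$.*

*Proof.* For $s\le4/9$, the right side of the first inequality equals $\frac13+\frac{4s}9-\frac{s^2}8$, which is at least $\frac13+\frac{3s}8$. For $s\ge4/9$, the left side is constant and the right side is increasing. The second inequality follows from $p\le1/2$. ∎

## 3 An Algorithm for Adaptive Inputs

We treat both parts of Theorem 1.1 together. Set
$$(\kappa,\gamma):=\Big(1.93,\ \frac{23}{324}\Big)\ \text{ in general},\qquad(\kappa,\gamma):=\Big(1.86,\ \frac{625}{4374}\Big)\ \text{ for triangle-free inputs}.$$
In both cases $\kappa-2+\gamma>0.0009$.

Let $\varepsilon>0$ be a small absolute constant, fixed in the proof of Lemma 3.11. Constants hidden in $O(\varepsilon)$ are absolute. We assume $\Delta\ge C\ln n$, where $C$ is sufficiently large in terms of $\varepsilon$.

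The palette has $\lfloor\kappa\Delta\rfloor$ colors, of which $M:=\lceil3\Delta/2\rceil$ are designated as *shared*. Let
$$D:=\Delta+\lceil\varepsilon\Delta\rceil,\qquad h_v:=\frac1{D-d_v}\le\frac1{\varepsilon\Delta}.$$
At each vertex, every shared color has one of three statuses: *reserved*, *open* or *closed*. To *release* a reserved color is to make it open. A color is *used* at $v$ if some edge of $v$ has that color. We write $B_v$ for the set of colors used or reserved at $v$.

For bookkeeping, a shared color can also be permanently *flagged* for a pair of vertices. Flags do not influence the randomized algorithm.

> **Algorithm 1: Reserve and Offer**
>
> **Initialization.** Each vertex reserves each shared color independently with probability $D/M$. The other shared colors are open at that vertex.
>
> **On arrival of an edge $e=uv$:**
>
> 1. Let $N_e$ be the set of palette colors outside $B_u\cup B_v$. If $|N_e|<\varepsilon\Delta$, **fail**.
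> 2. For $(a,b)\in\{(u,v),(v,u)\}$, let $L_{ab}$ be the set of colors reserved at $a$ and open at $b$. Set $\theta_{ab}:=\min\big\{1,\ \frac{p(d_b/\Delta)}{h_a|L_{ab}|}\big\}$, with $\theta_{ab}:=1$ if $L_{ab}=\emptyset$.
> 3. Make at most one offer. For each $(a,b)$ and $c\in L_{ab}$, the event "$a$ offers $c$ to $b$" has probability $\theta_{ab}h_a$. In this event, $a$ releases $c$, and $c$ becomes closed at $b$.
> 4. Draw $f\in N_e$ uniformly at random. If a color was offered and is not used at its receiver, give $e$ that color. Otherwise, give $e$ the color $f$.
> 5. Each endpoint $a$, with other endpoint $b$, independently releases each of its remaining reserved colors $c$. It does so with probability $\frac{(1-\theta_{ab})h_a}{1-\theta_{ab}h_a}$ if $c\in L_{ab}$, and with probability $h_a$ otherwise.
> 6. For the pair $\{u,v\}$, flag the offered color, if any, and flag $f$ if it is shared. Also flag, independently with probability $1/|N_e|$, each color outside $N_e$ that was open at both endpoints when $e$ arrived.

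Step 3 is well defined, since the offers in each of the two directions have total probability at most $1/2$.

**Observation 3.1.** *Until the algorithm fails, its coloring is proper. At every vertex, reserved colors are unused and closed colors are used. Every shared color assigned to an edge $uv$ is flagged for $\{u,v\}$.*

*Proof.* Use induction on the edges. The color $f$ is neither used nor reserved at either endpoint. A color offered by $a$ to $b$ is unused at $a$, and it is assigned only if it is also unused at $b$. After the offer it is reserved at neither endpoint. It is then used at $b$, whether or not it was assigned to $e$. The last claim follows from Step 6. ∎

It remains to show that the algorithm does not fail. The following is our main technical result.

**Theorem 3.2.** *If $\Delta\ge C\ln n$, then with probability at least $1-n^{-5}$, Algorithm 1 does not fail, even against an adaptive adversary.*

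Section 3.1 defines *balanced* executions and compares them with an idealized process. Section 3.2 shows that balanced executions never fail. Section 3.3 shows how to stay balanced, first with high probability and then deterministically.

### 3.1 Comparing the Palette with One Idealized Color

The way a shared color evolves depends very little on the rest of the state.

**Observation 3.3.** *Condition on everything before Step 3 for an edge $e=uv$. A fixed shared color then changes according to the following rules, and in no other way.*

1. *If it is reserved at both endpoints, they release it independently, with probabilities $h_u$ and $h_v$.*
2. *If it is reserved at $a$ and open at $b$, it is offered and flagged with probability $\theta_{ab}h_a$. It is released without an offer with probability $(1-\theta_{ab})h_a$.*
3. *If it is reserved at $a$ and closed at $b$, it is released with probability $h_a$.*
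4. *If it is open at both endpoints, it is flagged with probability $1/|N_e|$.*

This is immediate from the algorithm. For rule 4, note that every shared color in $N_e$ is open at both endpoints, because closed colors are used.

Now fix a prefix of an execution that has not failed. Regard its edges and the numbers $\theta_{ab}$ and $|N_e|$ at each edge as *constants*. The *idealized color* is a single color that is initialized as in Algorithm 1 and then follows rules 1–4 with fresh randomness. We write $\Pr^*$ for probabilities in this process.

The following equivalent description will be useful. Each vertex $v$ independently draws $\tau_v$, which equals each of $0,\dots,D-1$ with probability $1/M$, and equals $-1$ otherwise. The color is reserved at $v$ as long as $d_v\le\tau_v$. So $v$ releases it at the edge that raises $d_v$ from $\tau_v$ to $\tau_v+1$.

Each edge $e=ab$ also has three independent coins. Two are offer coins, with success probabilities $\theta_{ab}$ and $\theta_{ba}$. The third is a flag coin, with success probability $1/|N_e|$, and is used in rule 4.

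**Definition 3.4.** Vertex $a$ *reaches* $b$ at an edge $e=ab$ if $a$ releases the idealized color at $e$, the offer coin from $a$ to $b$ succeeds, and the color is not reserved at $b$ when $e$ arrives.

The first vertex to reach $b$ makes an offer to $b$. Hence the color is closed at $b$ exactly when $b$ has been reached. Crucially, whether $a$ has reached $b$ depends only on $\tau_a$, $\tau_b$ and the offer coins from $a$ to $b$.

We next define the counters. For a pair $u,v$, the *type* of a shared color consists of its statuses at $u$ and $v$ and its flag for $\{u,v\}$. There are 18 types. For $W\subseteq V\setminus\{u,v\}$, let $X(u,v,W)\in\mathbb R^{18}$ count, by type, the shared colors that are reserved at every vertex of $W$. Let $Y(u,v,W)$ be $M$ times the corresponding vector of probabilities for the idealized color.

We omit $u,v$ when they are clear. Below, $\|\cdot\|$ denotes the $\ell_1$ norm and its operator norm, and primes denote values after an edge is processed.

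**Lemma 3.5.** *For each edge $e$ and each $(u,v,W)$, there are matrices $T$ and $U$ and a vertex $z$, determined before Step 3, such that*
$$\mathbb E[X'(W)\mid\text{past}]=TX(W)+UX(W\cup\{z\}),\qquad Y'(W)=TY(W)+UY(W\cup\{z\}).$$
*They satisfy $\|T\|\le1$, $\|T-I\|\le\frac4{\varepsilon\Delta}$ and $\|U\|\le\frac2{\varepsilon\Delta}$. The term with $U$ is present only if $e$ joins $u$ or $v$ to a vertex $z\notin W\cup\{u,v\}$. If $e$ does not touch $W\cup\{u,v\}$, then $T=I$.*

*Proof.* Real and idealized colors follow the same rules, so it suffices to examine these rules. By rules 1–3, an endpoint $a$ releases a reserved color with probability $h_a$, whatever the color's status at the other endpoint.

Suppose $e=uz$ with $z\notin W\cup\{u,v\}$; the case $e=vz$ is symmetric. Let $T$ be the stochastic matrix describing releases by $u$. It gives the transitions of all counted colors that are not reserved at $z$. Colors reserved at $z$ have one additional transition, from open to closed at $u$, with probability $\theta_{zu}h_z$. Their transition matrix is therefore $T+U$, with $\|U\|\le2h_z$.

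In every other case, the type of a counted color determines both the law of its next type and its chance of remaining reserved throughout $W$. This gives a substochastic matrix $T$ and no second term.

Finally, a given color changes at $e$ with probability at most $2/(\varepsilon\Delta)$. This gives the bound on $\|T-I\|$. ∎

Define the *accumulated noise* $Z(u,v,W)$ as follows. After initialization, it equals $X(W)-Y(W)$. At each edge, it increases by $X'(W)-\mathbb E[X'(W)\mid\text{past}]$. The next definition uses two constants $k$ and $\eta$, which depend only on $\varepsilon$ and are chosen in Lemma 3.7.

**Definition 3.6.** A prefix of an execution is *balanced* if, at all times in it, every coordinate of every $Z(u,v,W)$ with $|W|\le k$ has absolute value at most $\eta\Delta$.

**Lemma 3.7.** *There are $k\in\mathbb N$ and $\eta\in(0,1)$, depending only on $\varepsilon$, such that throughout every balanced prefix and for all $u\ne v$,*
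$$\|X(u,v,\emptyset)-Y(u,v,\emptyset)\|\le\varepsilon^2\Delta.$$

*Proof.* Fix $u,v$. Let $E(W):=X(W)-Y(W)$ and $F(W):=E(W)-Z(W)$. Initially $F(W)=0$. By Lemma 3.5,
$$F'(W)=TF(W)+(T-I)Z(W)+UE(W\cup\{z\}).$$
For $|W|\le k$, at most $(k+2)\Delta$ edges have $T\ne I$, and $\|Z(W)\|\le18\eta\Delta$. Since $\|T\|\le1$, at every time we have
$$\|E(W)\|\le\eta'\Delta+\frac2{\varepsilon\Delta}\sum_e\|E(W\cup\{z_e\})\|,\qquad\eta':=18\eta\Big(1+\frac{4(k+2)}\varepsilon\Big).$$
The sum is over the past edges $e$ that join $u$ or $v$ to some $z_e\notin W\cup\{u,v\}$. Each term is evaluated just before its edge arrived.

Let $g_i(j)$ be the maximum of $\|E(W)\|$ over all $|W|\le i$ and all times at which at most $j$ edges touching $\{u,v\}$ have arrived. Then $g_k(j)\le2M$, and for $i<k$,
$$g_i(j)\le\eta'\Delta+\frac2{\varepsilon\Delta}\sum_{j'<j}g_{i+1}(j').$$
Apply this inequality $k$ times, using $\sum_{j'<j}\binom{j'}{l}=\binom j{l+1}$. For $j\le2\Delta$, we get
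$$g_0(j)\le\eta'\Delta\sum_{l<k}\Big(\frac2{\varepsilon\Delta}\Big)^l\binom jl+2M\Big(\frac2{\varepsilon\Delta}\Big)^k\binom jk\le\eta'\Delta\, e^{4/\varepsilon}+2M\,\frac{(4/\varepsilon)^k}{k!}.$$
Choose $k$ so that the second term is at most $\varepsilon^2\Delta/2$. Then choose $\eta$ so that the first term is too. ∎

### 3.2 Proof that Balanced Executions Never Fail

Throughout this subsection we fix a balanced prefix that has not failed, and study its idealized color. We first show that offers are received at the intended rate. For an edge $e=ab$, let
$$\mu_e(a,b):=M\cdot\Pr\nolimits^*[a\text{ offers the color to }b\text{ at }e].$$

**Lemma 3.8.** *If $d_b=s\Delta$ when $e=ab$ arrives, then $p(s)-O(\varepsilon)\le\mu_e(a,b)\le p(s)+\varepsilon$. Consequently, whenever $d_b=s\Delta$, the sum of $\mu_e(\cdot,b)$ over the edges of $b$ so far lies between $(H(s)-O(\varepsilon))\Delta$ and $(H(s)+\varepsilon)\Delta$.*

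*Proof.* Let $L^*:=M\Pr^*[\text{reserved at }a\text{ and open at }b]$, so that $\mu_e(a,b)=\theta_{ab}h_aL^*$. By Lemma 3.7, $h_a|L^*-|L_{ab}||\le\varepsilon$. By the definition of $\theta_{ab}$,
$$\big|\mu_e(a,b)-\min\{p(s),\,h_a|L_{ab}|\}\big|\le\varepsilon.\tag{1}$$
This proves the upper bound for each edge. Since $p$ is nondecreasing, it also proves the upper bound on the sum.

For the lower bound, note that $M\Pr^*[\text{reserved at }a]=1/h_a$. Hence $h_aL^*=\Pr^*[\text{open at }b\mid\text{reserved at }a]$.

Conditioning on the color being reserved at $a$ does not affect $\tau_b$, or whether vertices other than $a$ have reached $b$. It also rules out that $a$ has reached $b$. So it cannot increase the probability that the color is closed at $b$. By the upper bound on the sum, that probability is at most $(H(s)+\varepsilon)\Delta/M$. Therefore
$$h_aL^*\ge1-\frac{D-d_b}M-\frac{(H(s)+\varepsilon)\Delta}M\ge\frac13+\frac23\big(s-H(s)\big)-O(\varepsilon)\ge p(s)-O(\varepsilon),$$
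where the last step is Fact 2.3. Together with (1), this proves the lower bound for each edge. Summing over the edges of $b$ completes the proof. ∎

Now consider a newly arriving edge $e=uv$. Write $d_u=s\Delta$ and $d_v=t\Delta$. Let $x_e\Delta$ be the number of earlier edges between $u$ and $v$, and put
$$y_e:=\sqrt{(1-s)(1-t)},\qquad\varphi(y):=\frac y4+\frac{y^2}6.$$

Let $G_u$ be the event that the idealized color is reserved at $u$, or that $u$ has been reached by a vertex other than $v$. Define $G_v$ symmetrically. On $G_u\cap G_v$, the color is open at neither endpoint. The next lemma is the source of our gain over greedy.

**Lemma 3.9.** *If $x_e\le0.15$, then*
$$M\Pr\nolimits^*[G_u\cap G_v]\ge\big(\gamma-0.31x_e+\varphi(y_e)-O(\varepsilon)\big)\Delta.$$

*Proof.* Write $x=x_e$ and $y=y_e$. In this proof, $z$ and $w$ range over $V\setminus\{u,v\}$.

*Step 1: a covariance bound.* Let $q_z$ be the probability, given $\tau_u$, that $z$ has reached $u$. Let $q'_z$ be the probability, given $\tau_v$, that $z$ has reached $v$. Let $I_u$ and $I_v$ indicate that the color is not reserved at $u$ and at $v$, respectively.

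A vertex releases the color at most once, so it cannot reach both $u$ and $v$. Given $\tau_u$ and $\tau_v$, different vertices $z$ act independently. Thus
$$\Pr\nolimits^*[\overline{G_u}\cap\overline{G_v}]=\mathbb E^*\Big[I_uI_v\prod_z(1-q_z-q'_z)\Big].$$
Apply Fact 2.2 to the factors $(1-q_z)(1-q'_z)-q_zq'_z$, and use the independence of $\tau_u$ and $\tau_v$. This gives
$$\Pr\nolimits^*[\overline{G_u}\cap\overline{G_v}]\ge\Pr\nolimits^*[\overline{G_u}]\Pr\nolimits^*[\overline{G_v}]-\sum_z\pi_z\pi'_z.$$
Here $\pi_z:=\mathbb E^*\big[I_uq_z\prod_{w\ne z}(1-q_w)\big]$ is the probability that $z$ is the only vertex other than $v$ to have reached $u$, and $\pi'_z$ is defined symmetrically. Complementing both events preserves their covariance, so
$$\Pr\nolimits^*[G_u\cap G_v]\ge\Pr\nolimits^*[G_u]\Pr\nolimits^*[G_v]-\sum_z\pi_z\pi'_z.\tag{2}$$

*Step 2: passing to offers.* Let $\rho$ be the probability that the color is reserved at $u$, and let $a_z$ be the probability that $z$ has offered it to $u$. Let $b_z$ be the probability of the following event: either $z$ has offered the color to $u$, or $v$ has done so and $z$ is the only other vertex to have reached $u$.

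These events are disjoint for different $z$. They are contained in $G_u$, and they exclude the color being reserved at $u$. Hence
$$\Pr\nolimits^*[G_u]\ge\rho+\sum_zb_z,\qquad b_z\ge\max\{a_z,\pi_z\}.$$
Define $\rho',a'_z,b'_z$ likewise for $v$. By (2),
$$\Pr\nolimits^*[G_u\cap G_v]\ge\Big(\rho+\sum_zb_z\Big)\Big(\rho'+\sum_zb'_z\Big)-\sum_zb_zb'_z.$$
After expansion, the right side is a polynomial with nonnegative coefficients. We may therefore replace $b_z,b'_z$ by the smaller numbers $a_z,a'_z$. Put $\alpha_z:=Ma_z/\Delta$ and $\alpha'_z:=Ma'_z/\Delta$. Since $M\rho/\Delta\ge1-s$ and $M\rho'/\Delta\ge1-t$, we obtain
$$\frac M\Delta\Pr\nolimits^*[G_u\cap G_v]\ge\frac\Delta M\Big[\Big(1-s+\sum_z\alpha_z\Big)\Big(1-t+\sum_z\alpha'_z\Big)-\sum_z\alpha_z\alpha'_z\Big].\tag{3}$$

*Step 3: estimating the terms.* By Lemma 3.8, $\sum_z\alpha_z\ge H(s)-x/2-O(\varepsilon)$, where $x/2$ accounts for the omitted offers from $v$. By Fact 2.3, the first factor in (3) is thus at least
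$$H_1-\frac x2+\frac{1-s}2-O(\varepsilon).$$
The analogous bound holds for the second factor. We have $H_1-x/2\ge3/8$ and $(1-s)+(1-t)\ge2y$. So the product of the two factors is at least
$$H_1^2-H_1x+\frac{3y}8+\frac{y^2}4-O(\varepsilon).$$

If the input is triangle-free, then $u$ and $v$ have no common neighbor, and $\sum_z\alpha_z\alpha'_z=0$.

In general, $z$ has at most $\Delta$ edges, so Lemma 3.8 gives $\alpha_z+\alpha'_z\le\frac12+\varepsilon$. It also gives $\sum_z(\alpha_z+\alpha'_z)\le2H_1+2\varepsilon$, where $\frac12<2H_1<1$. Under these constraints, the sum of squares is largest when one term equals $\frac12+\varepsilon$ and a second term holds the remainder. Hence
$$\sum_z\alpha_z\alpha'_z\le\frac14\sum_z(\alpha_z+\alpha'_z)^2\le\frac14\Big(\frac14+\Big(2H_1-\frac12\Big)^2\Big)+O(\varepsilon)=\frac{629}{5832}+O(\varepsilon).$$

Substitute these estimates into (3), with $\Delta/M=2/3-O(\varepsilon)$. The lemma follows from
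$$\frac23H_1^2=\frac{625}{4374},\qquad\frac23\Big(H_1^2-\frac{629}{5832}\Big)=\frac{23}{324},\qquad\frac23H_1=\frac{25}{81}<0.31.\qquad∎$$

Lemma 3.9 loses $0.31$ for each earlier edge between $u$ and $v$. On the other hand, the color of such an edge is itself common to $u$ and $v$. To add the two sources of overlap, we must bound how often they count the same color. The flags serve this purpose.

**Lemma 3.10.** *Let $e'$ be an earlier edge between $u$ and $v$, and suppose that $|N_{e'}|\ge\varphi(y_{e'})\Delta$. Then*
$$M\Pr\nolimits^*[\text{the color is flagged at }e'\text{, and }G_u\cap G_v\text{ holds}]\le0.69.$$

*Proof.* Let $s'\Delta$ and $t'\Delta$ be the degrees of $u$ and $v$ when $e'$ arrived. Write $y=y_{e'}$ and $\zeta=2y/3$, so that $0<\zeta\le2/3$.

Suppose the color is flagged at $e'$. Then it was closed at neither endpoint before $e'$, and it is reserved at neither endpoint after $e'$. For $G_u\cap G_v$ to hold, both $u$ and $v$ must therefore be reached after $e'$, by vertices outside $\{u,v\}$. These two vertices are distinct.

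Let $A$ be the event that two distinct vertices outside $\{u,v\}$ release the color after $e'$, one at an edge to $u$ and the other at an edge to $v$. A union bound over pairs of edges gives
$$\Pr\nolimits^*[A]\le\frac{(1-s')\Delta\cdot(1-t')\Delta}{M^2}=\frac{y^2\Delta^2}{M^2}.$$

Being flagged at $e'$ implies one of the following three events:

- $v$ releases the color at $e'$, and it was not reserved at $u$;
- $u$ releases the color at $e'$, and it was not reserved at $v$;
- it was reserved at neither endpoint, and the flag coin of $e'$ succeeds.

Their union depends only on $\tau_u$, $\tau_v$ and the flag coin, so it is independent of $A$.

Let $\ell_u$ and $\ell_v$ be the probabilities that the color was not reserved at $u$ and at $v$ when $e'$ arrived. Then
$$\ell_u=1-\frac{D-s'\Delta}M\le1-\frac23(1-s'),$$
and similarly for $\ell_v$. Thus $\ell_u+\ell_v\le2(1-\zeta)$ and $\ell_u\ell_v\le(1-\zeta)^2$. Also, $\varphi(y)=\frac38\zeta(1+\zeta)$. The quantity in the lemma is therefore at most
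$$\begin{aligned}
\frac{y^2\Delta^2}{M^2}\Big(\ell_u+\ell_v+\frac{M\ell_u\ell_v}{|N_{e'}|}\Big)
&\le2\zeta^2(1-\zeta)+\frac{4\zeta(1-\zeta)^2}{1+\zeta}\\
&=\frac{4\zeta(1-\zeta)}{1+\zeta}\Big(1-\frac{\zeta(1-\zeta)}2\Big).
\end{aligned}$$
The last factor is at most one. Finally,
$$\frac{\zeta(1-\zeta)}{1+\zeta}=3-(1+\zeta)-\frac2{1+\zeta}\le3-2\sqrt2,$$
and $4(3-2\sqrt2)<0.69$. ∎

We can now show that there is always room for the next edge.

**Lemma 3.11.** *Let $\varepsilon$ be a sufficiently small absolute constant. If the execution is balanced up to the arrival of $e$, then $|N_e|\ge\varepsilon\Delta$. If in addition $x_e\le0.15$, then $|N_e|\ge(\varepsilon+\varphi(y_e))\Delta$.*

*Proof.* We use induction on the edges. In particular, the algorithm has not failed before $e=uv$.

By Lemma 3.7, at most $D-d_u+\varepsilon^2\Delta$ colors are reserved at $u$. Exactly $d_u$ colors are used there. Hence $|B_u|\le(1+O(\varepsilon))\Delta$, and likewise for $v$. It follows that
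$$|N_e|\ge(\kappa-2-O(\varepsilon))\Delta+|B_u\cap B_v|.\tag{4}$$
The colors of the $x_e\Delta$ earlier edges between $u$ and $v$ lie in $B_u\cap B_v$. If $x_e>0.15$, then (4) gives $|N_e|\ge(0.01-O(\varepsilon))\Delta$.

Now let $x_e\le0.15$. By Observation 3.1, $B_u\cap B_v$ also contains every shared color that is open at neither endpoint. Those among them that are not flagged for $\{u,v\}$ differ from the colors of the edges between $u$ and $v$. By Lemma 3.7,
$$|B_u\cap B_v|\ge x_e\Delta+M\Pr\nolimits^*[G_u\cap G_v\text{, and not flagged for }\{u,v\}]-\varepsilon^2\Delta.$$
Every earlier edge $e'$ between $u$ and $v$ has $x_{e'}<x_e$. By induction, it satisfies the hypothesis of Lemma 3.10. Combining Lemmas 3.9 and 3.10 gives
$$|B_u\cap B_v|\ge\big(x_e+\gamma-0.31x_e+\varphi(y_e)-0.69x_e-O(\varepsilon)\big)\Delta=\big(\gamma+\varphi(y_e)-O(\varepsilon)\big)\Delta.$$
By (4), $|N_e|\ge(0.0009+\varphi(y_e)-O(\varepsilon))\Delta$.

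The hidden constants are absolute and do not grow with the induction. So both claims hold once $\varepsilon$ is small enough. ∎

### 3.3 From Balanced Executions to a Deterministic Algorithm

We divide an execution into *rounds*. Each of the first $M$ rounds initializes one shared color at all vertices. Each later round processes one edge.

A *test* is one coordinate of some $Z(u,v,W)$ with $|W|\le k$. There are at most $18n^{k+2}$ tests. The value $Z_j$ of test $j$ is a sum of increments, one per round, each with conditional mean zero. In an initialization round, the increment is the indicator that the color is counted, minus the probability of this event.

A round is *relevant* to a test if it is an initialization round, or if its edge touches $W\cup\{u,v\}$. Other rounds leave the test unchanged. Each test has at most $M+(k+2)\Delta\le(k+4)\Delta$ relevant rounds.

**Lemma 3.12.** *Every increment $\xi$ of a test satisfies $\mathbb E[e^{|\xi|}\mid\text{past}]\le\Gamma:=e^{4+12/\varepsilon}$.*

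*Proof.* In an initialization round, $|\xi|\le1$.

In an edge round, let $J$ be the number of colors whose status or flag changes. Then $|\xi|\le J+\mathbb EJ$. Apart from the offered color and $f$, colors change only through the coins in Steps 5 and 6. Given the offer and $f$, these coins are independent. There are at most $2M\le4\Delta$ of them, and each succeeds with probability at most $1/(\varepsilon\Delta)$. Hence $\mathbb EJ\le2+4/\varepsilon$ and $\mathbb Ee^J\le e^{2+8/\varepsilon}$. ∎

Set $\lambda:=\eta/(2\Gamma(k+4))$. Let $m_j$ be the number of rounds so far that were relevant to test $j$, and define
$$\Phi:=\sum_j\big(e^{\lambda Z_j}+e^{-\lambda Z_j}\big)\,e^{-\lambda^2\Gamma m_j}.$$
Initially $\Phi\le36n^{k+2}$. By Fact 2.1 and Lemma 3.12, no round increases $\Phi$ in conditional expectation, whichever edge the adversary presents.

**Lemma 3.13.** *If $C$ is large enough and $\Phi\le36n^{k+7}$ at all times so far, then the execution is balanced.*

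*Proof.* For each test $j$,
$$\lambda|Z_j|\le\ln(36n^{k+7})+\lambda^2\Gamma(k+4)\Delta=\ln(36n^{k+7})+\frac{\lambda\eta\Delta}2.$$
The numbers $k$, $\lambda$ and $\eta$ are constants. So for $\Delta\ge C\ln n$ with $C$ large enough, the right side is at most $\lambda\eta\Delta$. ∎

*Proof of Theorem 3.2.* Freeze $\Phi$ if the algorithm fails. By Ville's inequality, $\Phi$ stays at most $36n^{k+7}$ with probability at least $1-n^{-5}$. In this event the execution is balanced by Lemma 3.13, and it does not fail by Lemma 3.11. ∎

*Proof of Theorem 1.1.* Run Algorithm 1, but in each round select an outcome of positive probability that does not increase $\Phi$. Such an outcome exists, because the round does not increase $\Phi$ in expectation. The noise is still measured against the expectations of the randomized round.

Lemmas 3.11 and 3.13 apply to every sequence of outcomes, however it was selected. So this deterministic algorithm never fails. By Observation 3.1, it properly colors all edges with at most $\kappa\Delta$ colors.

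A suitable outcome can be found by the method of conditional expectations.

- In an initialization round, fix the $n$ independent bits one at a time. Each test depends on at most $k+2$ of them.
- In an edge round, try all $O(\Delta^2)$ choices of the offer and $f$. Then fix the $O(\Delta)$ remaining coins one at a time. Given the offer and $f$, different colors evolve independently. The conditional expectation of each term of $\Phi$ is therefore an explicit product over the colors.

There are $O(n^{k+2})$ terms and polynomially many decisions. It suffices to evaluate the conditional expectations to inverse-polynomial relative precision, so that $\Phi$ grows by a total factor of at most $2$. Lemma 3.13 allows for this. The running time is thus polynomial in $n$ and $\Delta$, with an exponent that is a large absolute constant. ∎

## 4 A Lower Bound for Randomized Algorithms

The construction of [BMN92] joins a new vertex to $\Delta$ vertices that have used the same colors. An oblivious adversary must guess these vertices, and each guess succeeds with probability $2^{-O(\Delta)}$. With parallel edges, $r$ guesses suffice in place of $\Delta$, at a loss of $\lceil\Delta/r\rceil$ colors.

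*Proof of Theorem 1.2.* Put
$$b:=\lceil\Delta/r\rceil,\qquad m:=\lfloor n/3\rfloor,\qquad Q:=2^{2\Delta+1},\qquad g:=\lfloor m/(rQ)\rfloor.$$
Consider the following random input, drawn independently of the algorithm.

1. Present $m$ disjoint pairs $u_i,u'_i$, each joined by $\Delta-b$ parallel edges.
2. Present $g$ new vertices. Each picks $r$ of the vertices $u_i$, one at a time, uniformly among those not picked before. It is joined to them by $\Delta$ edges in total, with at most $b$ edges to each.

The resulting multigraph is bipartite, has maximum degree $\Delta$, and has at most $n$ vertices.

Fix the algorithm's random bits. If it uses at least $2\Delta$ colors in the first phase, we are done. Otherwise, there are at most $Q/2$ possible color sets for a pair. So some set $A$ of $\Delta-b$ colors is the color set of at least $2m/Q$ pairs.

The second phase makes at most $m/Q$ picks. Hence each pick, conditioned on the earlier ones, selects a vertex with color set $A$ with probability at least $1/Q$. For each new vertex, all $r$ picks do so with conditional probability at least $Q^{-r}$. When this happens, the $\Delta$ edges of the new vertex receive distinct colors outside $A$. The algorithm then uses at least $2\Delta-b$ colors.

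Our assumption on $\Delta$ gives $Q^{r+1}\le2^{9r\Delta/2}\le\sqrt n$ and $r\le\log_2n$. The probability that no new vertex has this property is therefore at most
$$\exp(-gQ^{-r})=\exp\big(-\Omega(\sqrt n/\log n)\big)=o(1).$$
By averaging over the input distribution, some fixed input forces $2\Delta-b$ colors with probability $1-o(1)$ over the algorithm's random bits. ∎
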